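\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\depth{\operatorname{depth}\nolimits}

\begin{document}

\title[Essential relations and two-way automata]
{Essential relations and the determinization of two-way automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a two-way nondeterministic finite automaton with $n$ states, over an arbitrary alphabet.
We prove that $A$ is equivalent to a two-way deterministic automaton with $2^{O(n\log n)}$ states.
The classical construction gives $2^{O(n^2)}$ states, and $2^{\Omega(n)}$ are known to be necessary.
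The proof turns the structure theory of essential relations, due to Bouc and Th\'evenaz,
into a procedure which lowers the width of a computation graph by one.
Each of the $O(n)$ rounds has only $O(\log n)$ bits of its own,
and all rounds borrow the same array of registers.
\end{abstract}

\maketitle


\section{Introduction}

\noindent
Let $\Sigma$ be a finite alphabet. A {\it two-way automaton\/} over $\Sigma$ has a finite set of states
and one read-only head. The input word is written between two endmarkers and the head starts on the left one.
A transition changes the state and moves the head by at most one cell, without crossing an endmarker.
The word is accepted if some computation reaches a final state.
We write 2NFA for a nondeterministic two-way automaton and 2DFA for a deterministic one.

Let $d(n)$ be the least integer such that every 2NFA with $n$ states, over any alphabet,
is equivalent to a 2DFA with at most $d(n)$ states.
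The problem of estimating $d(n)$ goes back to Sakoda and Sipser~\cite{SS}, in 1978.
Their conjecture that it is not polynomial was proved recently by OpenAI~\cite{O},
in the form $d(n)\geq 2^{\Omega(n)}$.
The only general upper bound that we know in the literature is $2^{O(n^2)}$.
It comes from Shepherdson's method~\cite{Sh}, which scans the input once
and stores a relation describing the prefix read so far.
For one-way deterministic simulation this order is optimal (see~\cite{Ka}).
Better two-way simulations are known for unary alphabets~\cite{GMP}
and for automata which make choices only at the endmarkers~\cite{GGP}.
This leaves the question whether, in general, the quadratic exponent is still needed
when the simulating automaton may move both ways. We show that it is not.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that every 2NFA with $n\geq2$ states, over any finite alphabet,
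is equivalent to a 2DFA which has at most $n^{cn}$ states and halts on every input.
\end{theorem}

Thus $\log d(n)$ lies between $\Omega(n)$ and $O(n\log n)$. We do not remove the remaining factor $\log n$.
For comparison, $n^{\Omega(n)}$ states are needed to simulate a 2NFA by a one-way unambiguous
automaton~\cite{PO}, and also to simulate a 2DFA by a one-way deterministic one~\cite{Ka}.

The proof follows the analysis of the monoid of relations by Bouc and Th\'evenaz~\cite{BT}.
They call a relation on a finite set {\it essential\/} if it does not factorize through a smaller set.
An essential relation contains a permutation, so it becomes reflexive after a renaming
\cite[Theorem~3.2]{BT}, and it has no two equal rows or columns \cite[Corollary~2.2]{BT}.
Moreover, modulo inessential relations and a nilpotent ideal, a product of reflexive relations vanishes
unless their union is contained in an order \cite[Theorem~5.3, Lemma~6.1]{BT}.
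We apply these ideas to the graph of all computations of a 2NFA, viewed as a product of relations.
Where no permutation is present, the graph can be narrowed (Section~3).
Where the relations are reflexive but keep closing cycles, nilpotency narrows it after polynomially
many cycles (Section~4). Between the cycles, the relations lie in an order, and their product can be
found by counting paths (Section~7). The facts we need are proved directly, in their two-way form.

One round lowers the width by one, so it can be allowed only $O(\log n)$ bits,
which is too little to hold a single set of states. The rounds therefore share an array of registers,
which each of them borrows with unknown contents and gives back unchanged.
This is the catalytic computation of~\cite{BCKLS}, which has its origin in~\cite{BC}.
Sharing registers between the levels of a recursion, and summing over roots of unity,
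are ideas of Cook and Mertz~\cite{CM}. The way in which we count paths modulo primes,
including the shift in Lemma~\ref{entries}, follows Cook and Pyne~\cite{CP}.
These methods do not suffice here, because the input has no bound on its length,
so that a nonzero number of paths may be divisible by every available prime.
We overcome this with a tree on the positions of the input, which selects boundedly many of them
and can be traversed without marking the tape. The selected positions are related to the turtle programs
of~\cite{STV} and to their use in~\cite{FK}.


\section{Diagrams}

\noindent
A {\it boundary\/} is a finite set $X=X^+\sqcup X^-$, whose elements are called {\it forward\/} and
{\it backward wires\/}. Its {\it width\/} is $|X|$.
Let $X$ and $Y$ be two boundaries, regarded as disjoint and drawn on the left and on the right.
A {\it diagram\/} from $X$ to $Y$ is a subset
$$T\subseteq (X^+\cup Y^-)\times(Y^+\cup X^-)\,.$$
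The wires in the first factor are the {\it inputs\/} of $T$, and those in the second are its {\it outputs\/}.
These are the tables of~\cite{Sh}, and the partitioned binary relations of~\cite{MM}.

A {\it word\/} is a sequence $T_1\cdots T_\ell$, where the {\it letter\/} $T_i$ is a diagram
from $X_{i-1}$ to~$X_i$. Its {\it width\/} is the largest width of its boundaries.
Its graph has the disjoint union of the $X_i$ as vertices and the pairs of the $T_i$ as directed edges.
Its {\it product\/} is the diagram from $X_0$ to $X_\ell$ formed by all pairs (input, output)
which are joined by a path. If a factor of a word is replaced by a word with the same product,
the product of the whole is unchanged, since a path can be cut where it enters and leaves the factor.

We use three kinds of letters.
\begin{itemize}
\item A {\it Hall letter\/} is a diagram $T$ from $X$ to $Y$ with a chosen bijection $\pi:X\to Y$,
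preserving directions, such that $(x,\pi(x))\in T$ for $x\in X^+$ and $(\pi(x),x)\in T$ for $x\in X^-$.
\item The {\it deletion\/} $D_x$, from $X$ to $X-\{x\}$, joins every wire other than $x$ to its copy,
in the direction of that wire, and has no other pair.
\item The {\it creation\/} $C_x$, from $X-\{x\}$ to $X$, is defined in the same way.
\end{itemize}
A word in these letters is {\it admissible\/} if its first and last boundaries each consist of one
forward wire. An admissible word is {\it live\/} if its product is nonempty.

\begin{lemma}\label{automata}
Let $A$ be a 2NFA with $n$ states. One can replace each tape symbol, including the endmarkers,
by a fixed word with at most $4n+5$ letters, in such a way that every input $u$ becomes an admissible word
$w(u)$ of width at most $4n+4$, which is live if and only if $A$ accepts~$u$.
\end{lemma}

\begin{proof}
Add a state $f$, which may be entered from any final state and which moves to the right
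until it falls off the right endmarker. Between two cells, put one forward and one backward wire for each state,
standing for a crossing in that state and that direction.
At the far left put one forward wire for the initial state, and at the far right one for~$f$.
The diagram of a symbol contains a pair if $A$ can enter the cell by the first wire and,
after some stationary moves, leave it by the second.
Then $u$ is accepted if and only if the product of these diagrams is nonempty.

Let $T$ be one of them, from $X$ to $Y$. Let $H$ be the Hall letter from $X\sqcup Y$ to $X\sqcup Y$
whose bijection is the identity and whose other pairs are those of~$T$,
the wires of $X$ being taken on the left and those of $Y$ on the right.
Create the wires of $Y$ one by one, apply $H$, and delete the wires of~$X$.
This word has product $T$ and satisfies the stated bounds.
\end{proof}

A {\it run\/} is a word of Hall letters. Its boundaries all have the same width~$r$,
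and the chosen bijections join their wires into $r$ {\it tracks\/},
each of which is a directed path across the run. We name the wires by their tracks.
In each letter a track has an input end and an output end,
so the letter becomes a reflexive relation on the set $V$ of tracks.
Its pairs $(x,y)$ with $x\neq y$ are called {\it chords\/}.
A chord is {\it straight\/} if $x$ and $y$ have the same direction, a {\it left turn\/} if $x$ is forward
and $y$ is backward, and a {\it right turn\/} if $x$ is backward and $y$ is forward.
The product of a run is a Hall letter on the same tracks.
For the empty run it is the diagonal~$\Delta$.

For a Hall letter $T$, let $S(T)$ be the set of all $(x,y)\in V\times V$ such that the left end of $x$ and
the right end of $y$ form a pair of~$T$, in one direction or the other.
So $S(T)$ consists of~$\Delta$, the straight forward chords, and the reversed straight backward chords.
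Relations on $V$ are composed from left to right.

\begin{lemma}\label{runs}
Let $T_1\cdots T_\ell$ be a run, with product $P$.
\begin{itemize}
\item[(a)] $P$ contains the product of every factor of the run.
\item[(b)] $P$ is unchanged if we remove a left turn which also occurs in a later letter,
or a right turn which also occurs in an earlier letter.
\item[(c)] If no letter has a turn, then $P$ has no turn and $S(P)=S(T_1)\cdots S(T_\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A path in the factor extends along the tracks at both ends.

(b) Instead of using the left turn $(x,y)$, a path can follow $x$ up to the later letter, turn there,
and come back along~$y$. Right turns are similar.

(c) Every path keeps its direction and crosses each letter once.
\end{proof}


\section{Permutations}

\noindent
The highest parts of a word consist of a creation, a run and a deletion.
We show that such a part either contains a permutation or factorizes through a smaller boundary.
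This is the alternative of \cite[Theorem~3.2]{BT}. In our situation it depends on one augmenting path.

Let $T$ be a Hall letter with set of tracks $V$, and let $\alpha,\kappa\in V$.
Write $S=S(T)$ and let $Z$ be the set of tracks reachable from $\kappa$ in the directed graph~$S$,
including $\kappa$ itself.

\begin{lemma}\label{peak}
Let $P$ be the product of $C_\alpha T D_\kappa$.
\begin{itemize}
\item[(a)] If $\kappa=x_0,x_1,\ldots,x_h=\alpha$ is a path in $S$ with distinct vertices, where $h\geq0$,
then $P$ is a Hall letter from $V-\{\alpha\}$ to $V-\{\kappa\}$.
Its bijection maps $x_i$ to $x_{i+1}$ for $i<h$ and fixes the other tracks.
\item[(b)] If $\alpha\notin Z$, then $P$ is the product of $T_1D_\kappa C_\alpha T_2$, where $T_1$ and $T_2$
are the following Hall letters on $V-\{\alpha\}$ and on $V-\{\kappa\}$.
The turns of $T_1$ are the left turns of $T$ which do not involve~$\alpha$,
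those of $T_2$ are the right turns of $T$ which do not involve~$\kappa$, and
$$S(T_1)=\Delta\cup\{(x,y)\in S\mid x\in Z\}\,,\qquad
S(T_2)=\Delta\cup\{(x,y)\in S\mid x\notin Z,\ y\neq\kappa\}\,.$$
\end{itemize}
In both cases, $P$ is the product of a word of width $|V|-1$ with at most four letters.
\end{lemma}

\begin{proof}
Note that $P$ is obtained from $T$ by removing the left end of $\alpha$ and the right end of~$\kappa$.

(a) The given map is a bijection from $V-\{\alpha\}$ to $V-\{\kappa\}$ and its graph is contained in~$S$.
It preserves directions, because $S$ does.

(b) The definitions make sense, because $Z$ is closed under $S$, contains $\kappa$ and does not
contain~$\alpha$. Since $T_1$ has no right turn and $T_2$ has no left turn, the turns in the product of
$T_1D_\kappa C_\alpha T_2$ are those of $T_1$ and~$T_2$, which are the turns of~$P$.
For the same reason, a path across this word crosses each letter once.
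Read such a path from left to right, starting from a track $x\neq\alpha$.
If $x\in Z$, then $T_1$ leads to the tracks $y$ with $(x,y)\in S$. They lie in $Z$,
the deletion removes $y=\kappa$, and $T_2$ fixes the others.
If $x\notin Z$, then $T_1$ fixes $x$, it is not deleted,
and $T_2$ leads to the tracks $y\neq\kappa$ with $(x,y)\in S$.
In both cases we obtain exactly the pairs of~$P$.
\end{proof}


\section{Cycles and nilpotency}

\noindent
A run $T_1\cdots T_\ell$ is called {\it cyclic\/} if its straight chords contain a directed cycle,
that is, if the union of the relations $S(T_i)$ is not contained in an order.
We shall see that many cycles force the product to factorize through a smaller boundary.

Let $P$ be a Hall letter. Two distinct forward tracks $x,y$ are {\it twins\/} in $P$ if
$(z,x)\in P\Leftrightarrow(z,y)\in P$ for every track~$z$.
Two distinct backward tracks $x,y$ are {\it twins\/} if
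$(x,z)\in P\Leftrightarrow(y,z)\in P$ for every~$z$.

\begin{lemma}\label{twins}
Let $x,y$ be twins in $P$. Let $E$ be the Hall letter whose only chord is $(x,y)$ if they are forward,
and $(y,x)$ if they are backward. Then the product of $PD_yC_yE$ is $P$.
\end{lemma}

\begin{proof}
In the forward case, the effect of $D_yC_yE$ is to replace the pairs $(z,y)$ of $P$ by one pair $(z,y)$ for
each $(z,x)\in P$. In the backward case, it replaces the pairs $(y,z)$ by one pair $(y,z)$ for each
$(x,z)\in P$.
\end{proof}

\begin{lemma}\label{nilpotent}
If a run of width $r$ is a concatenation of $r^2$ cyclic runs,
then it has a nonempty prefix whose product has twins.
\end{lemma}

\begin{proof}
Let $P_k$ be the product of the first $k$ factors. By Lemma~\ref{runs},
$\Delta=P_0\subseteq P_1\subseteq\cdots\subseteq P_{r^2}\subseteq V\times V$,
so $P_{k-1}=P_k$ for some $k\geq1$. Let $(u,v)$ be a straight chord in the $k$-th factor.

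Suppose that $u$ and $v$ are forward and that $(z,u)\in P_{k-1}$.
A path for this pair can be continued along $u$, through the chord, and along~$v$.
If $z$ is backward, we also extend it at its beginning along~$z$. Therefore $(z,v)\in P_k$.
Since $P_{k-1}=P_k$, we have shown that $(z,u)\in P_k$ implies $(z,v)\in P_k$.
If $u$ and $v$ are backward, the same argument shows that $(v,z)\in P_k$ implies $(u,z)\in P_k$.
Hence any two tracks on a cycle of straight chords of the $k$-th factor are twins in~$P_k$.
\end{proof}

Now fix a run $w=T_1\cdots T_\ell$ of width $r\geq2$.
A cyclic factor is {\it minimal\/} if none of its proper factors is cyclic.
The first letter of a minimal cyclic factor will be called a {\it start\/}.
A letter is {\it special\/} if it is a start, or if it contains the last occurrence in $w$ of some left turn,
or the first occurrence of some right turn.
A {\it gap\/} is a maximal nonempty factor without special letters.
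A gap is not cyclic, since otherwise it would contain a start.

The {\it contraction\/} $w^\flat$ is the run obtained by replacing each gap $T_i\cdots T_j$
by the single Hall letter $T$ without turns such that $S(T)=S(T_i)\cdots S(T_j)$.

\begin{proposition}\label{contraction}
Let $w$ be a run of width $r\geq2$.
\begin{itemize}
\item[(a)] $w^\flat$ and $w$ have the same product.
\item[(b)] Every factor of $w^\flat$ with $4r^4$ letters has a nonempty prefix whose product has twins.
\end{itemize}
\end{proposition}

\begin{proof}
(a) By Lemma~\ref{runs}(b), we can remove all turns from the gaps. Then Lemma~\ref{runs}(c) applies to each gap.

(b) Let $[s_k,e_k]$, for $k=1,2,\ldots$, be the intervals occupied by the minimal cyclic factors of~$w$.
None contains another, so we can number them so that both $s_k$ and $e_k$ increase strictly.
By minimality, the letter in position $s_k$ has a straight chord $c_k$
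which does not occur in the positions $s_k+1,\ldots,e_k$.
If $k\leq k'<k''$ and $s_{k''}\leq e_k$, then $s_{k'}<s_{k''}\leq e_{k'}$, and so $c_{k'}\neq c_{k''}$.
There are fewer than $r^2$ chords, hence $e_k<s_{k+r^2}$ whenever the latter exists.
Thus the letters of $w$ from position $s_k$ to position $s_{k+r^2}-1$ form a cyclic run.
So do the corresponding letters of~$w^\flat$,
because the letter replacing a gap contains all the straight chords of that gap.

Consider $4r^4$ consecutive letters of $w^\flat$. Two gaps are never adjacent,
so at least $2r^4$ of these letters are special. At most $r^2$ are special on account of a turn.
Hence at least $2r^4-r^2\geq r^4+1$ of them are starts.
By the previous paragraph, our factor begins with a concatenation of $r^2$ cyclic runs,
the first one being extended to the left if necessary. Now apply Lemma~\ref{nilpotent}.
\end{proof}


\section{Readers}

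\noindent
The words constructed above will never be written down. In this section, we explain how an automaton
can read them. We fix $n$ and put $N=4n+4$. All words have width at most $N$ and all constants are absolute.
The wires of each boundary are numbered $1,2,\ldots$, and deletions and creations preserve
the order of the remaining wires.

The {\it bank\/} is an array of $2N$ registers with values in $\Z/M\Z$, where $M=N^{c_0+2}$.
The constant $c_0$ is chosen so that every prime used below is at most~$N^{c_0}$.

A {\it reader\/} for an admissible word is a deterministic device with a head, initially on the first letter.
It can move its head by one letter in either direction, and tell whether the current letter is the first
or the last. It also answers questions on the current letter: its kind, the widths of its boundaries,
the direction of a wire, the deleted or created wire, the value of the chosen bijection at a wire,
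and whether a given pair belongs to the letter. Each of these operations may use the bank, under one rule:
\begin{center}
{\it it must work whatever the bank contains, and leave the bank as it found it.}
\end{center}

A {\it routine\/} is a terminating procedure which calls the operations of a given reader,
has $O(\log N)$ bits of private memory, obeys the same rule, and brings the head back to where it started.
A quantity is {\it computable\/} if a routine returns it. Routines may call one another.
The depth of such calls will always be bounded by an absolute constant,
so that their private memories add up to $O(\log N)$ bits.
The routines which actually use the bank all come from the appendix.

Suppose that a word $w'$ is associated to each word $w$ of some class.
We say that $w'$ is {\it readable from\/} $w$ if one program, with $O(\log N)$ bits of private memory,
turns any reader for any such $w$ into a reader for~$w'$.
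Part of this memory may be kept between operations, to record the position of the new head.

\begin{lemma}\label{stack}
Let $w_0=w(u)$ be the word of Lemma~\ref{automata}, and suppose that $w_j$ is readable from $w_{j-1}$
for $1\leq j\leq t$, where $t=O(n)$. Then a 2DFA with $2^{O(n\log n)}$ states, running on the input $u$,
can act as a reader for $w_t$.
\end{lemma}

\begin{proof}
A reader for $w_0$ only has to remember its position in the word replacing the scanned symbol.
Its answers depend on this position, the question and the symbol,
so they can be built into the transition function.
Put the programs for $w_1,\ldots,w_t$ on top of it, all with the same bank.
An operation for $w_j$ calls only operations for $w_{j-1}$, which do not touch its private memory and which
restore the bank. So each program works as specified,
and at most one operation of each reader is in progress at any time.
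The state of the automaton consists of the bank and of the $t+1$ private memories,
including their program counters. This makes $O(N\log N)$ bits.
\end{proof}

Inside a run, a procedure can {\it carry\/} a track. This means that it stores the number of the track
at the left boundary of the current letter, and updates it at each move, using the chosen bijection or
its inverse. It can thus carry a bounded number of tracks and chords, and recognize a chord wherever it occurs.
This is our only way of returning to a position after a long walk.

\begin{lemma}\label{special}
Suppose that the head is on a Hall letter of width at least~$2$.
It is computable whether this letter is special in the maximal run containing it.
\end{lemma}

\begin{proof}
Let $i$ be the current position. The ends of the run are recognized from the kinds of the letters.
Let $c$ be a chord of~$T_i$. If we walk to the right while carrying~$c$,
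without going beyond the next occurrence of $c$ or the end of the run,
then we can return to $i$, by walking back to the preceding occurrence of~$c$.
In particular we can test whether $T_i$ contains the last occurrence of~$c$ and, symmetrically, the first one.
This deals with the turns.

If $[i,j]$ is a minimal cyclic factor, then $T_i$ has a chord $c$ which occurs nowhere else in $[i,j]$,
and $T_j$ has a chord $c'$ which occurs nowhere else in $[i,j]$.
So we try all pairs $(c,c')$ with $c$ in~$T_i$. For each of them we look for the first position $j\geq i$
containing~$c'$, and give up if the run ends first or if $c$ occurs in $i+1,\ldots,j$.
When $j$ exists, the head can go back and forth in $[i,j]$, recognizing the two ends by $c$ and~$c'$.
It is then computable whether a given chord occurs in $[i,j]$, in $[i+1,j]$, or in $[i,j-1]$.
By Corollary~\ref{distance}, it is computable which of these three factors are cyclic.
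The letter $T_i$ is a start if and only if, for some pair $(c,c')$, the first is cyclic and the others are not.
\end{proof}


\section{Short runs}

\noindent
We first compute the product of a run of polynomial length. Its graph has too many vertices for
Corollary~\ref{distance}. But the tracks make the transfer matrices invertible,
and this reduces the problem to matrices of size~$r$.

\begin{proposition}\label{short}
Suppose that the head is on the first letter of a run of width $r\geq2$, whose length $\ell\leq 8N^4$ is given.
Then the product of the run and its chosen bijection are computable.
\end{proposition}

\begin{proof}
We name the tracks by their numbers at the first boundary. With a counter, we can carry tracks to any letter
and come back. So the bijection is computable, as well as the entries of the $0$--$1$ matrix $A_i$
of the chords of the $i$-th letter.
Let $\Pi^+$ and $\Pi^-$ be the diagonal projections on the forward and backward tracks.

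Give weight $z$ to each chord and weight $1$ to the edges of the tracks.
Let $W_{st}\in\Z[[z]]$ be the sum of the weights of all walks from the input end of $s$ to the output end
of~$t$ in the whole run. Such a walk is determined by the chords it uses, so the coefficient of $z^h$ is at most
$(\ell r^2)^h$. The graph has $H=r(\ell+1)$ vertices.
Therefore $(s,t)$ belongs to the product if and only if $W_{st}\not\equiv0\pmod{z^{H+1}}$.

Fix $s$. Let $u_i$ be the row vector of the series counting the walks from the input end of $s$
to the wires of the $i$-th boundary. If $a_i$ is the corresponding vector for the inputs of the $i$-th letter,
then the vector for its outputs is $a_i(I+zA_i)$.
The left boundary of the letter consists of its forward inputs and its backward outputs,
and the right boundary of the other two. Hence
$$u_{i-1}=a_i(I+zA_i\Pi^-)\qquad\text{and}\qquad u_i=a_i(I+zA_i\Pi^+)\,.$$
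It follows that $u_\ell=u_0G$, where
$$G=G_1\cdots G_\ell\,,\qquad G_i=(I+zA_i\Pi^-)^{-1}(I+zA_i\Pi^+)\,.$$
The vector for the inputs of the whole run is $u_0\Pi^++u_\ell\Pi^-$, and it is the $s$-th unit vector.
The vector for its outputs is $u_0\Pi^-+u_\ell\Pi^+$. Since $G\equiv I\pmod z$, we obtain
$$W=\big(I+(G-I)\Pi^-\big)^{-1}\big(I+(G-I)\Pi^+\big)\,.$$

Every inverse in these formulas has the form $(I+E)^{-1}$ with $E\equiv0\pmod z$.
Replace it by $\sum_{j=0}^H(-E)^j$. This gives polynomial matrices $\widetilde G_i$, $\widetilde G$
and $\widetilde W$, with $\widetilde W\equiv W\pmod{z^{H+1}}$ and $\deg\widetilde W\leq\ell(H+1)^2$.
Put $D=\ell r^2(H+1)^2$. The coefficients of $W_{st}$ in degree at most $H$ are at most~$2^D$.
By Lemma~\ref{primes}, it suffices to compute them modulo each prime $p$ with $D<p\leq C_0D$.

For such a prime and for $\zeta\in\F_p^\times$, Proposition~\ref{products} shows successively
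that the entries of the following matrices over $\F_p$ are computable: the powers of $A_i\Pi^-$,
hence $\widetilde G_i(\zeta)$; then $\widetilde G(\zeta)$; then the powers of $(\widetilde G(\zeta)-I)\Pi^-$,
hence $\widetilde W(\zeta)$. This is a bounded number of nested routines.
Since $\deg\widetilde W<p-1$, formula~\eqref{coefficient} of the appendix gives the required coefficients.
\end{proof}


\section{Runs contained in an order}

\noindent
We now turn to the gaps, whose length is not bounded.
Let $T_1\cdots T_\ell$ be a run of width $r\geq2$ which is not cyclic.
Our aim is to compute $S(T_1)\cdots S(T_\ell)$.

It is convenient to have one pair at a time. Add a copy $\widehat y$ of each track~$y$.
Replace each letter $T_i$ by the list of the {\it arrows\/} $(x,\widehat y)$, for $(x,y)\in S(T_i)$ with $x\neq y$,
followed by the list of the arrows $(\widehat y,y)$, for all~$y$.
Each of the two lists is ordered according to the numbering at the left boundary of~$T_i$.
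We obtain a sequence $c_1,\ldots,c_L$, in which at most $\sigma=r^2$ distinct arrows occur.
These arrows form a graph on $2r$ vertices without directed cycles.

Say that $s$ {\it leads to\/} $t$ if some subsequence of $c_1,\ldots,c_L$, possibly empty,
is a path from $s$ to~$t$. For tracks $s$ and $t$, this holds if and only if $(s,t)\in S(T_1)\cdots S(T_\ell)$.
Indeed, a pair of $S(T_i)$ gives two consecutive arrows of a path.
Conversely, if a path uses $(x,\widehat y)$ in the list of $T_i$ and then $(\widehat y,y)$,
its next arrow can only come from a letter after~$T_i$.

\begin{example}
If the run consists of $\ell$ copies of a letter with one forward chord $(x,y)$,
the number of subsequences leading from $x$ to $y$ is $\ell(\ell+1)/2$.
This may be divisible by all the primes at our disposal.
So we must discard most positions before counting.
\end{example}

For $1\leq i\leq L$, let $p(i)$ be the largest $j<i$ with $c_j=c_i$, or $0$ if there is none.
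Put $p(0)=-1$. We make $\{0,\ldots,L\}$ into a tree with root~$0$, by declaring that the {\it parent\/} of $i$
is the largest $j<i$ such that $p(j)<p(i)$. This is the usual tree of previous smaller values,
applied to the function~$p$.

\begin{lemma}\label{tree}
The tree has the following properties.
\begin{itemize}
\item[(a)] A vertex $j$ and its descendants form an interval beginning at $j$.
\item[(b)] If $j$ is the parent of $i$, then $i$ is the first occurrence of $c_i$ after~$j$.
In particular every vertex has at most $\sigma$ children.
\item[(c)] If $p(i)\leq q<i$, then $\depth(i)\leq\depth(q)+\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By induction on $i-j$, a vertex $i>j$ is a descendant of $j$ if and only if
$p(k)>p(j)$ for all $k$ with $j<k\leq i$.

(b) We have $p(p(i))<p(i)$, hence $j\geq p(i)$.

(c) Consider the vertices $k$ on the path from the root to~$i$.
If $k>q$, then $p(k)\leq p(i)\leq q$, so $k$ is the first occurrence of its arrow after~$q$.
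This happens for at most $\sigma$ vertices. If $k\leq q$, then $k$ is $q$ or an ancestor of~$q$, by~(a).
\end{proof}

We {\it keep\/} the positions whose depth is between $1$ and $K=2r\sigma$.

\begin{corollary}\label{kept}
At most $\sigma^{K+1}$ positions are kept. If $s$ leads to $t$, it does so through kept positions.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma~\ref{tree}(b).
A path from $s$ to $t$ has fewer than $2r$ arrows. Choose its positions $i_1<i_2<\cdots$ as early as possible,
and put $i_0=0$. Then $p(i_k)\leq i_{k-1}$, so that $\depth(i_k)\leq k\sigma\leq K$ by Lemma~\ref{tree}(c).
\end{proof}

Assume from now on that the first and last letters of the run can be recognized by a routine.
A position in the sequence is represented by the head and by an arrow of the current letter,
with two additional flags for the two ends of the sequence.
An arrow can be carried, just like a chord.

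\begin{lemma}\label{walk}
With $O(\log N)$ bits of private memory, one can move from a vertex of the tree to its parent,
decide which arrows are those of its children, compare the positions of two children,
and move to the child having a given arrow.
\end{lemma}

\begin{proof}
Suppose that we are at $i\geq1$. Carrying $c_i$, we can go back and forth in the interval $[p(i),i]$.
If $p(i)=0$, the parent is the root. Otherwise, the positions $j$ with $p(i)\leq j<i$ and $p(j)<p(i)$
are exactly the first occurrences of the various arrows in the interval $[p(i),i-1]$,
and the parent is the last of them. One sweep from $p(i)$ tells whether an arrow occurs in the interval,
or which of two arrows occurs first. So we can find the arrow of the parent and return to~$i$,
and we can also move to the parent.

The children of the root are the first occurrences of all arrows, and we can always return to the root.
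So suppose that we are at $j\geq1$. A child $i$ satisfies $p(j)<p(i)\leq j$.
Hence its arrow $c$ occurs in $[p(j)+1,j]$, and $i$ is the first occurrence of $c$ after~$j$.
Whether an arrow $c$ occurs in $[p(j)+1,j]$ is tested by a sweep. Suppose that it does.
Walk to the right, carrying $c$ and $c_j$, until the next occurrence $i$ of $c$ or the end of the sequence.
In both cases we can return to~$j$: go left to the preceding occurrence of~$c$, which lies in $[p(j)+1,j]$,
and then go right to the first occurrence of $c_j$, without moving if $c=c_j$.
If $i$ exists, then $j$ is the first occurrence of $c_j$ in $[p(i),i-1]$.
So $i$ is a child of $j$ if and only if the arrow of its parent is~$c_j$, which we know how to test.
Finally, to compare two children, walk to the right until one of their two arrows appears, and return as above.
\end{proof}

\begin{proposition}\label{long}
Suppose that the head is on the first letter of a run $T_1\cdots T_\ell$ of width at least $2$ which is not cyclic,
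and whose first and last letters can be recognized by a routine.
Then the relation $S(T_1)\cdots S(T_\ell)$ and the composite of the chosen bijections are computable.
\end{proposition}

\begin{proof}
The composite bijection is found by carrying a track across the run.
For an arrow $c=(x,y)$, let $E_c$ be the matrix of size $2r$ with a single entry $1$ in position $(x,y)$.
Let $U$ be the product of the matrices $I+E_{c_i}$ over the kept positions~$i$, in increasing order.
The entry $U_{st}$ is the number of paths from $s$ to $t$ through kept positions.
By Corollary~\ref{kept}, it is nonzero if and only if $s$ leads to~$t$, and
$$U_{st}\leq(1+\sigma^{K+1})^{2r}=2^{O(r^4\log r)}\,.$$
By Lemma~\ref{primes}, it suffices to compute $U_{st}$ modulo primes of polynomial size.
By Lemma~\ref{entries}, it suffices to give elementary programs for $U$ and~$U^{-1}$.

Using Lemma~\ref{walk} and a depth counter, perform a depth-first traversal of the vertices of depth at
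most~$K$, taking children in increasing order. No stack is needed: on going up to a parent,
we carry the arrow of the child, which identifies it by Lemma~\ref{tree}(b).
By Lemma~\ref{tree}(a), the kept positions are first reached in increasing order.
On first reaching a position with arrow $(x,y)$, add coordinate $x$ to coordinate~$y$.

The coordinates are indexed by the tracks and their copies, numbered as at the current letter.
So whenever the traversal passes to an adjacent letter, we permute them by the chosen bijection or its inverse.
This is done by exchanges, each cycle of the permutation being rotated when its least element is met.
The traversal ends at the root, so the numbering is the same at the end as at the beginning,
and the program applies~$U$.
For $U^{-1}$, take children in decreasing order, and subtract on leaving a position for the last time.
\end{proof}


\section{Lowering the width}

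\noindent
We can now describe one round of the construction.

\begin{proposition}\label{round}
Let $2\leq r\leq N$. To each admissible word $w$ of width at most $r$, one can associate admissible words
$w'$, $w''$, $w'''$, all with the same product as $w$ and each readable from the previous one,
such that $w'''$ has width at most $r-1$.
\end{proposition}

\begin{proof}
In this proof, a {\it top run\/} is a maximal nonempty run of width~$r$.
It is preceded by a creation and followed by a deletion, because the extreme boundaries have width~$1$.

{\it First step.} Let $w'$ be obtained by contracting every top run of~$w$.
The product is unchanged, by Proposition~\ref{contraction}(a).
By Lemma~\ref{special}, we can recognize the gaps and their ends.
When the head of $w'$ is on a letter replacing a gap, the head of $w$ rests on the first letter of that gap,
and questions are answered by Proposition~\ref{long}.
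Questions on the other letters are passed to the reader of~$w$.
To move, we walk to the resting position for the adjacent letter of~$w'$.

{\it Second step.} Cut each top run of $w'$, from left to right, into groups of $4r^4$ letters,
with possibly one shorter group at the end. By Proposition~\ref{contraction}(b), each full group has a nonempty
prefix whose product has twins. Take the shortest such prefix and the least pair $x,y$ of twins,
and insert after the prefix the three letters $D_yC_yE$ of Lemma~\ref{twins}.
The resulting word $w''$ has the same product and width at most~$r$.
Its top runs have at most $8r^4$ letters.

The reader of $w''$ remembers the index of the current letter in its group and,
when it is on an inserted letter, which of the three it is.
When it enters a top run of $w'$ from the right, it finds the index by walking to the beginning
of that run and back, counting modulo~$4r^4$. From the index it can locate the group and see whether it is full.
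It then finds the prefix and the twins by Proposition~\ref{short}.

{\it Third step.} Every boundary of width $r$ in $w''$ lies inside a unique factor $C_\alpha vD_\kappa$,
where $v$ is a top run or is empty. These factors do not overlap.
Let $T$ be the product of $v$, which is computable by Proposition~\ref{short}.
We obtain $w'''$ by replacing each such factor by the word given by Lemma~\ref{peak}.
The product is unchanged and the width is at most $r-1$.

While the head of $w'''$ is in this word, the head of $w''$ rests on $C_\alpha$,
and the reader remembers an index between $1$ and~$4$.
By Corollary~\ref{distance}, distances in $S(T)$ are computable, hence so is membership in the set~$Z$.
If $\alpha\in Z$, we use the path which starts from $\kappa$ and always goes to the least successor
that is closer to~$\alpha$. It can be followed while storing one vertex at a time.
Thus all questions on the new letters can be answered.
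The inner boundaries are numbered in the order which the tracks have just after~$C_\alpha$,
and the last Hall letter converts this to the original numbering of the right boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start from the word $w(u)$ of Lemma~\ref{automata} and apply Proposition~\ref{round} for $r=N,N-1,\ldots,2$.
We reach an admissible word of width~$1$, which is live if and only if $u$ is accepted.
If all its letters are Hall letters, its track shows that it is live.
Otherwise, the first letter of another kind is a deletion, so some boundary is empty and the word is not live.
By Lemma~\ref{stack}, a 2DFA with $2^{O(n\log n)}$ states can read this word.
It scans it once, accepts if it sees no deletion, and halts in either case.
\end{proof}

The construction is explicit, and this has a consequence for space complexity.

\begin{corollary}\label{space}
Let a directed graph with $m$ vertices be given with a partition into a sequence of layers of size at most $b$,
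such that every edge lies within a layer or joins two consecutive layers, in either direction.
Then reachability between two given vertices can be decided in deterministic space $O(b\log b+\log m)$.
This is logarithmic space when $b=O(\log m/\log\log m)$.
\end{corollary}

\begin{proof}
View the layers as the cells of a tape. A 2NFA with $b+O(1)$ states walks to the source and then follows edges.
A Turing machine can simulate our 2DFA, storing its state and the position of its head.
Indeed, the programs for $w_1,w_2,\ldots$ are produced uniformly from $N$ and $r$,
and a question on $w_0$ only needs a search inside one layer, which takes space $O(b+\log m)$.
\end{proof}

\begin{remark}
The factor $\log n$ in Theorem~\ref{main} has two sources: each register of the bank has $O(\log n)$ bits,
and each round stores a bounded number of names of tracks and of small integers.
We do not know whether $d(n)=2^{O(n)}$.
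\end{remark}


\section{Appendix on borrowed registers}

\noindent
This appendix contains the facts on the bank which were used above.
They are variants of the techniques of \cite{BC,BCKLS,CM,CP}, and we prove them in the form that we need.
All primes are at most~$N^{c_0}$ and all vectors are row vectors.

An {\it elementary program\/} over $\F_p$ is a terminating procedure with $O(\log N)$ bits of private memory,
which may call routines and operations of the reader, and which brings the head back to where it started.
Along the way it issues instructions, to be applied to a vector of dimension at most~$2N$ that it cannot inspect.
An instruction either exchanges two coordinates or adds a multiple of one coordinate to another one.
The whole sequence of instructions multiplies the vector by an invertible matrix,
and we say that the program {\it applies\/} this matrix.

\begin{lemma}\label{entries}
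If $U$ and $U^{-1}$ are applied by elementary programs over $\F_p$, then the entries of $U$ are computable.
\end{lemma}

\begin{proof}
Represent the contents of the registers by integers in $[0,M-1]$, and let $M'=p\lfloor M/p\rfloor$.
For each register, fewer than $p$ values of $\beta\in\Z/M\Z$ move its content out of $[0,M'-1]$
when added to it. Since $2Np\leq M$, some $\beta$ is good for all registers.
Find one, store it in private memory, and add it to every register.
Now each content has the form $pa+b$ with $0\leq a<M'/p$ and $0\leq b<p$.
We leave the quotients $a$ alone and regard the residues $b$ as the coordinates of a vector $v$ over~$\F_p$.
The elementary programs can be executed on $v$, because the calls they make work for any contents of the bank
and restore them.

To find $U_{st}$, apply $U$, copy coordinate $t$ into private memory, and apply $U^{-1}$.
Then add $1$ to coordinate~$s$, do the same again, and subtract $1$ from coordinate~$s$.
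The two copied values are $(vU)_t$ and $(vU)_t+U_{st}$.
The vector is $v$ again, and subtracting $\beta$ restores the bank.
\end{proof}

\begin{lemma}\label{primes}
There is a constant $C_0$ such that, for every integer $D\geq2$, no integer between $1$ and $2^D$
is divisible by all the primes $p$ with $D<p\leq C_0D$.
\end{lemma}

\begin{proof}
By Chebyshev's estimates, the sum of $\log p$ over the primes $p\leq x$ lies between two positive constant
multiples of $x$, for $x\geq2$. So the product of the primes in question exceeds $2^D$ if $C_0$ is large enough.
\end{proof}

If $f\in\F_p[z]$ has degree less than $p-1$ and if $0\leq h<p-1$, then the coefficient of $z^h$ in $f$ is
\begin{equation}\label{coefficient}
-\sum_{\zeta\in\F_p^\times}\zeta^{-h}f(\zeta)\,,
\end{equation}
because $\sum_\zeta\zeta^j$ is $-1$ when $p-1$ divides $j$, and $0$ otherwise.
So the coefficients of $f$ are computable if its values are.

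\begin{proposition}\label{products}
Let $B_1,\ldots,B_\ell$ be square matrices of the same size, at most $N$, over $\F_p$, where $\ell<p-1$.
If the entries of $B_i$ are computable from $i$ and their position,
then the entries of $B_1\cdots B_\ell$ are computable.
\end{proposition}

\begin{proof}
Split the vector into two parts $v_0$ and $v_1$, with indices taken modulo~$2$.
For $\zeta\in\F_p^\times$, perform
$$v_i\leftarrow v_i+\zeta\,v_{i-1}B_i\qquad\text{for } i=1,\ldots,\ell\,.$$
This is an elementary program, and so is its inverse, which subtracts in the opposite order.
It applies a matrix of the form $U(\zeta)=(I+\zeta B_1')\cdots(I+\zeta B_\ell')$,
where $B_i'$ has the single nonzero block $B_i$, from part $i-1$ to part~$i$.
The entries of $U(z)$ have degree at most $\ell$ and the coefficient of $z^\ell$ is $B_1'\cdots B_\ell'$,
whose block from part $0$ to part $\ell$ is $B_1\cdots B_\ell$.
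The result follows from Lemma~\ref{entries} and formula~\eqref{coefficient}.
\end{proof}

\begin{corollary}\label{distance}
If the edges of a directed graph with at most $N$ vertices are computable, then so are its distances,
and it is computable whether it has a directed cycle.
\end{corollary}

\begin{proof}
Let $B$ be the adjacency matrix with all diagonal entries set to~$1$. For $1\leq\ell\leq N$,
the distance from $s$ to $t$ is at most $\ell$ if and only if the $(s,t)$ entry of $B^\ell$ is nonzero.
This entry is at most $N^\ell\leq2^{N^2}$, so Lemma~\ref{primes} and Proposition~\ref{products} apply.
There is a cycle if and only if, for some edge $(x,y)$, the distance from $y$ to $x$ is finite.
\end{proof}


\end{document}
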